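\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Simply Connected Wandering Domains:\\ Minimal Growth and Baker's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the slowest growth of an entire function with a simply connected wandering domain is $\log M_f(r)\sim\log r\,\log\log\log r/\log2$. Every Jordan domain, and more generally every interior component of a full compact set, is a wandering domain of a function with this growth, and of a function of any prescribed order in $[0,\infty]$. We also construct entire functions of every order in $[0,\frac12]$ with an unbounded wandering domain. This disproves Baker's conjecture of 1981.
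\end{abstract}

\section{Introduction}
Let $f$ be a transcendental entire function with iterates $f^n$. Its \emph{Fatou set} $F(f)$ is the largest open set on which the iterates are normal, and $J(f)=\C\setminus F(f)$ is its \emph{Julia set}. A component $U$ of $F(f)$ is a \emph{wandering domain} if the sets $f^n(U)$ lie in pairwise distinct components. Polynomials have no wandering domains \cite{Sul}, while transcendental functions may have them \cite{B76}. It is therefore natural to ask how slowly a function with a wandering domain of a given kind can grow. Growth is measured by $M_f(r)=\max_{|z|=r}|f(z)|$ or, more coarsely, by the \emph{order} $\limsup_{r\to\infty}\log\log M_f(r)/\log r$.

Gl\"ucksam and Pardo-Sim\'on \cite{GP} proved that a bounded simply connected domain with analytic boundary is a wandering domain, with univalent iterates, of a function of any given order in $(0,1)$. We remove the assumption on the boundary, cover all orders, and find the optimal growth. A compact set is called \emph{full} if its complement is connected.

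\begin{thm}\label{thm:A}
For every non-empty full compact set $K\subset\C$ there is a transcendental entire function $f$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item $f^n\to\infty$ uniformly on $K$, and every $f^n$ is injective on $K$;
\item $\partial K\subset J(f)$, and every component of $\inter K$ is a wandering domain of $f$;
\item $\log M_f(r)\le\bigl(\frac1{\log 2}+o(1)\bigr)\log r\,\log\log\log r$ as $r\to\infty$.
\end{enumerate}
For every $\alpha\in[0,\infty]$ there is also a transcendental entire function of order $\alpha$ satisfying (a) and (b).
\end{thm}

The bound in (c) cannot be improved, not even in the constant or along a sequence of radii.

\begin{thm}\label{thm:B}
If a transcendental entire function $f$ has a simply connected Fatou component containing a point with unbounded orbit, then
\[
\liminf_{r\to\infty}\frac{\log M_f(r)}{\log r\,\log\log\log r}\ge\frac1{\log 2}.
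\]
\end{thm}

Orbits in wandering domains are always unbounded. This was recently proved in \cite[Theorem 1.1]{PRW}, in \cite{DPU}, and by Ye (see \cite{Ye}). Hence Theorem~\ref{thm:B} applies to every simply connected wandering domain; we make no other use of that result. Theorem~\ref{thm:B} also gives a negative answer to the question in \cite[\S6.5]{BR} of whether functions of arbitrarily slow growth can have an escaping Fatou component while all their Fatou components are simply connected.

We now compare this with earlier work. Boc Thaler \cite{BT} used approximation theory, in the tradition of \cite{EL}, to prescribe the shape of a wandering domain. Mart\'i-Pete, Rempe and Waterman \cite{MRW} obtained (a) and (b) for all full compact sets. Neither paper controls the growth. Sixsmith \cite{Six} gave an example of order zero, but did not prescribe its shape. Taking $K=\C\setminus W$ in Theorems~\ref{thm:A} and~\ref{thm:B} gives the following.

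\begin{cor}\label{cor}
Let $U$ be a bounded domain such that $\partial U=\partial W$, where $W$ is the unbounded component of $\C\setminus\overline U$. Then $U$ is a wandering domain, with univalent iterates, of an entire function with $\log M_f(r)\sim\log r\,\log\log\log r/\log 2$, and of an entire function of any given order in $[0,\infty]$.
\end{cor}

This includes all Jordan domains and the bounded Lakes of Wada. It is asked in \cite{MRW} whether a bounded simply connected Fatou component can have any other shape; we do not settle that question.

We turn to \emph{unbounded} domains. Baker's conjecture \cite{B81} states that a transcendental entire function of order less than $\frac12$ has no unbounded Fatou component. It is known for periodic and preperiodic components \cite{Zh}, for functions of positive lower order \cite{Wa}, for real functions with real zeros \cite{NRS}, and under a sufficiently strong growth restriction \cite{RS}. It is listed as open in \cite{GP} and \cite{BC}. Unbounded wandering domains of each order in $(\frac12,1]$ were constructed in \cite{EGP}. We show that the conjecture is false.

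\begin{thm}\label{thm:C}
For every $\alpha\in[0,\frac12]$ there is a transcendental entire function of order $\alpha$ with an unbounded wandering domain.
\end{thm}

Our main tool is to prescribe the critical points of $f$. The triple logarithm arises as follows. Passing near a simple critical point can square the relative size of a small set, so $N$ critical points can reduce it to about $\exp(-2^N)$. Such a set survives about $2^N$ expanding iterates, during which $\log\log|z|$ increases by about $2^N$. Shrinking a wandering set at critical points is a familiar device, see for example \cite{Bis}. We cut out $K$ as in \cite{BT,MRW}, by sending points near $\partial K$ to a fixed point.

For Theorem~\ref{thm:C} we adapt an idea of Rippon and Stallard \cite{RS}, who slowed down orbits on the negative axis by placing zeros of high multiplicity in their way. Their functions satisfy Baker's conjecture, because images of long curves wind around the origin; compare \cite{NRS}. We use critical points in place of zeros, so that long curves are compressed without winding. We then move the critical points slightly off the axis, so that one end of a curve is slowed down and the other catches up. As in \cite{MS}, the parameters come from a fixed point theorem.

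\medskip\noindent\textbf{Structure of the article.}
Section 2 contains notation and two lemmas. Section 3 reduces Theorem~\ref{thm:A} to the construction of certain families of entire functions, and Section 4 constructs them. Sections 5 and 6 prove Theorems~\ref{thm:B} and~\ref{thm:C}; they depend only on Section 2.

\section{Preliminaries}
\subsection{Notation}
We write $B(z,r)$ for open disks, $\D=B(0,1)$, and $\ii$ for the imaginary unit. In Sections 4 and 6 the constants in $O(\cdot)$ and $\asymp$ are numerical. We use the following standard facts. If $U$ is a bounded Fatou component, then $f^n$ maps $U$ properly onto a Fatou component. Every component of the preimage of a simply connected domain under an entire function is simply connected.

\subsection{The approximation method}
\begin{lem}\label{lem:int}
Let $P'(t)=Na\prod_{i=1}^{N-1}(t-c_i)$ with $|c_i|\le\gamma$, let $Q$ be a polynomial, and let $E(t)=\prod_c(1-t/c)$ with $\sum_c1/|c|\le\sigma$. If $N\gamma\le|z|=r\le1/\sigma$, then
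\[
\int_0^zP'QE\,dt=\int_0^zNat^{N-1}Q\,dt+O\Bigl(\Bigl(\frac{N\gamma}r+\sigma r\Bigr)|a|r^N\max_{|t|\le r}|Q|\Bigr).
\]
\end{lem}
\begin{proof}
For $|t|\le r$ we have $|E(t)-1|\le2\sigma r$, and hence
\[|P'E-Nat^{N-1}|\le N|a|\bigl((1+2\sigma r)(|t|+\gamma)^{N-1}-|t|^{N-1}\bigr).\]
The integral of the right side along a radius is at most $|a|\bigl((1+2\sigma r)(r+\gamma)^N-r^N\bigr)$.
\end{proof}

\subsection{Conformal maps}
We use Baker's theorem \cite{B84} that if a transcendental entire function has a multiply connected Fatou component, then all its Fatou components are bounded.

\begin{lem}\label{lem:koebe}
If $U$ is a simply connected Fatou component and $\xi\in J(f)$, then
\[|(f^n)'(z)|\le4|f^n(z)-\xi|/\dist(z,\partial U)\qquad(z\in U,\ n\ge0).\]
\end{lem}
\begin{proof}
The component $U_n\supset f^n(U)$ is simply connected. Otherwise $U$ would be bounded, and $U_n$ would be a proper image of a simply connected domain, hence simply connected after all. Since $\xi\notin U_n$, the claim follows from the Schwarz lemma and Koebe's $\frac14$-theorem.
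\end{proof}

\section{Approximating the shape}
Fix a large integer $J$. A sequence $\mathbf q=(q_j)_{j\ge J}$ of polynomials of degrees $d_j\ge2$ is \emph{admissible} if, for each $j$, we have $\sum_{i=J}^j(d_i-2)\le\sqrt j$, all coefficients of $q_j$ have modulus at most $e^j$, and the leading one has modulus at least $e^{-j}$. For $\Lambda\ge1$ put $Q_\Lambda(\zeta)=\zeta+\zeta^2/\Lambda$.

\begin{dfn}
A \emph{carrier} assigns to each admissible $\mathbf q$ an entire function $f$ with $f(0)=0$, integers $0=n_J<n_{J+1}<\cdots$, invertible affine maps $\pi_j$ and numbers $S_j\ge64e^j$. We require that $n_j,\pi_j,S_j$ depend only on the $q_i$ with $i<j$, and that the maps $H_j=\pi_{j+1}^{-1}\circ f^{n_{j+1}-n_j}\circ\pi_j$ satisfy the following.
\begin{enumerate}[label=$(C_{\arabic*})$]
\item\label{C1} $|H_j-q_j|\le2^{-j}$ on $B(0,j)$. The infimum of $|f^n\circ\pi_j|$ over $B(0,j)$ and $0\le n\le n_{j+1}-n_j$ tends to $\infty$ with $j$.
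\item\label{C2} If $q_j=Q_\Lambda$, then $\pi_j(B(0,S_j))$ contains a zero of $f$, and $H_j(B(0,s))\supset B(0,s^2/4\Lambda)$ whenever $s\ge16\Lambda$ and $s^2/4\Lambda\le S_{j+1}$.
\item\label{C3} If $d_j=2$ for all large $j$, then $\log S_j=o(2^j)$.
\item\label{C4} If $\mathbf q^{l}$ agrees with $\mathbf q$ below the index $l$, then the corresponding functions tend to $f$ locally uniformly as $l\to\infty$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:shape}
Suppose that a carrier is given for every large $J$, and let $K\subset B(0,\frac12)$ be non-empty, compact and full. Then there are $J$ and an admissible $\mathbf q$, with infinitely many terms of the form $Q_\Lambda$, such that $\pi_J^{-1}\circ f\circ\pi_J$ satisfies (a) and (b) of Theorem~\ref{thm:A}.
\end{prop}

\begin{proof}
Take points $b_k\in\partial K$ such that every tail of $(b_k)$ is dense in $\partial K$. Choose inductively full compact neighbourhoods $L_k\subset\D$ of $K$ and closed disks $\Delta_k\subset B(b_k,1/k)$ such that $L_{k+1}$ and $\Delta_k$ are disjoint subsets of $\inter L_k$. Choose $0<\eta_k\le1/(3k)$ so small that every holomorphic map on $\inter L_k$ within $3\eta_k$ of the identity is injective near $L_{k+1}\cup\Delta_k$. Put $\Lambda_k=8/\eta_k$ and $\Psi_j=\pi_j^{-1}\circ f^{n_j}\circ\pi_J$, so that $\Psi_{j+1}=H_j\circ\Psi_j$.

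We choose indices $J=j_1<j_2<\cdots$ with $2^{j_k}\ge\Lambda_k$, and the polynomials $q_j$ for $j<j_k$, so that \emph{every} admissible continuation satisfies
\begin{equation}\label{eq:ind}
|\Psi_{j_k}-\mathrm{id}|<\eta_k\text{ on }L_k,\qquad\text{and}\qquad\Psi_{j_k}(\Delta_{k-1})\supset B(0,16\Lambda_k)\text{ if }k\ge2.
\end{equation}
For $k=1$ it suffices to take $J$ large. Suppose that stage $k$ has been reached. Let $\mathbf q^*$ be the continuation with $q_j=Q_{\Lambda(j)}$ for all $j\ge j_k$, where $\Lambda(j)=2^{j-j_k}\Lambda_k$. Call an admissible sequence \emph{$l$-standard} if it agrees with $\mathbf q^*$ below the index $l$.

\paragraph*{The shape converges.} For an $l$-standard sequence, \ref{C1} and induction give $|\Psi_j|\le2$ and $|\Psi_{j+1}-\Psi_j|\le2^{-j}+4/\Lambda(j)$ on $L_k$ for $j_k\le j<l$. Thus
\begin{equation}\label{eq:near}
|\Psi_j-\mathrm{id}|<3\eta_k\quad\text{on }L_k,\qquad j_k\le j\le l.
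\end{equation}
In particular the maps $\Psi_j^*$ belonging to $\mathbf q^*$ converge on $L_k$ to a map $\psi$ that is injective near $L_{k+1}\cup\Delta_k$. For $j_k\le i\le l$,
\[
|\Psi_l-\psi|\le|\Psi_i-\Psi^*_i|+2\sum_{j\ge i}\bigl(2^{-j}+4/\Lambda(j)\bigr).
\]
By \ref{C4}, it follows that $\sup_{L_k}|\Psi_l-\psi|\to0$ as $l\to\infty$, uniformly over all $l$-standard sequences.

\paragraph*{The disk $\Delta_{k-1}$ reaches a zero.} Let $k\ge2$ and $s_j=8\Lambda(j)\,2^{2^{j-j_k}}$, so that $s_{j_k}=16\Lambda_k$ and $s_{j+1}=s_j^2/4\Lambda(j)$. By \ref{C3}, for $\mathbf q^*$ there is a first $i\ge j_k$ with $s_{i+1}>S_{i+1}$. Consider an $l$-standard sequence with $l>i+1$. By \eqref{eq:ind} and \ref{C2}, $\Psi_i(\Delta_{k-1})\supset B(0,s_i)$. Applying \ref{C2} with $s=(4\Lambda(i)S_{i+1})^{1/2}\in[16\Lambda(i),s_i]$ gives $\Psi_{i+1}(\Delta_{k-1})\supset B(0,S_{i+1})$. So some point of $\pi_J(\Delta_{k-1})$ is eventually mapped to the fixed point $0$.

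\paragraph*{The next stage.} Let $g$ be the identity near $L_{k+1}$. Near $\Delta_k$, let $g$ be an affine map of $\Delta_k$ onto $\overline{B(0,16\Lambda_{k+1}+1)}$. The set $\psi(L_{k+1}\cup\Delta_k)$ is full, being homeomorphic to a full compact set. Runge's theorem gives a polynomial $q$ with $|q\circ\psi-g|<\eta_{k+1}/2$ on $L_{k+1}\cup\Delta_k$. By Rouch\'e's theorem $q\circ\psi$ is not injective on this set, so $\deg q\ge2$.

Only now do we choose $l$. Follow $\mathbf q^*$ below $l$, and put $q_l=q$ and $j_{k+1}=l+1$. If $l$ is large, then this is admissible, $2^{l+1}\ge\Lambda_{k+1}$, the previous paragraph applies, and every continuation has $|\Psi_{l+1}-g|<\eta_{k+1}$ on $L_{k+1}\cup\Delta_k$. This gives \eqref{eq:ind} for $k+1$.

\paragraph*{The limiting function.} For the resulting $\mathbf q$, \eqref{eq:near} shows that $\Psi_j\to\mathrm{id}$ uniformly on $K$. So no iterate identifies two points of $\pi_J(K)$, and $f^n\to\infty$ uniformly there by \ref{C1}. Points with bounded orbit accumulate at every point of $\pi_J(\partial K)$, so this set lies in $J(f)$. Hence the components of $\pi_J(\inter K)$ are Fatou components. Their images are bounded Fatou components that tend uniformly to $\infty$, so they are wandering.
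\end{proof}

\section{Constructing the entire functions: the proof of Theorem~\ref{thm:A}}
Affine conjugation affects neither (c) nor the order. By Proposition~\ref{prop:shape}, it suffices to construct two carriers, one whose functions satisfy (c) and one that yields order $\alpha$. Throughout, $J$ is large.

\subsection{Minimal growth}
\paragraph*{The model map.} The charts are $\pi_j(\zeta)=p_j(1+\lambda_j\zeta)$. Write $R_j=|p_j|$, $|\lambda_j|=e^{-\ell_j}$ and $S_j=1/(2|\lambda_j|)$, and start with $\ell_J=2^J$, $p_J=\exp\exp2^J$, $\lambda_J>0$ and $R_{J-1}=1$. We shall maintain
\begin{equation}\label{eq:sizes}
\ell_j\ge2^j/j,\qquad\log\log R_j\ge\ell_j/j^2,\qquad R_j\ge R_{j-1}^{10}.
\end{equation}
In particular $e^{O(j\ell_j)}\le R_j^{1/100}$. Put
\[
E_j(z)=\frac{q_j'(\pi_j^{-1}(z))}{q_j'(\pi_j^{-1}(0))},\qquad f(z)=\int_0^zJt^{J-1}\prod_{j\ge J}E_j(t)\,dt.
\]
The critical points of $q_j$ have modulus at most $e^{3j}$, so $E_j$ is a product of $d_j-1$ factors $1-z/c$ with $|c/p_j-1|\le e^{3j-\ell_j}$. Let $a_jz^{N_j}$ be the leading term of $\int_0^zJt^{J-1}\prod_{i<j}E_i\,dt$. Then $j\le N_j\le j+\sqrt j$ and $(2R_{j-1})^{-N_j}\le|a_j|\le1$. Define
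\[
g_j(z)=\int_0^zN_ja_jt^{N_j-1}E_j(t)\,dt,\qquad w_0=g_j(p_j)=\mu_ja_jp_j^{N_j},\qquad\kappa_j=\frac{N_j\lambda_j}{\mu_j\,q_j'(-1/\lambda_j)}.
\]
By the beta integral, $\mu_j=\binom{N_j+d_j-1}{N_j}^{-1}+O(e^{4j-\ell_j})$. Hence $|\mu_j|=e^{O(j)}$ and $|\kappa_j|=|\lambda_j|^{d_j}e^{O(j)}$. With $N=N_{j+1}$ and $T=\lceil\ell_j/(j\log N)\rceil$, put
\[
w_{t+1}=a_{j+1}w_t^{N},\quad\lambda_{j+1}=N^T\kappa_j,\quad p_{j+1}=w_Te^{-\lambda_{j+1}q_j(0)},\quad n_{j+1}=n_j+T+1.
\]
Then
\begin{equation}\label{eq:ell}
\ell_{j+1}=(d_j-1/j)\ell_j+O(j).
\end{equation}
We have $|w_0|\ge R_j^{N_j/2}$, $|w_{t+1}|\ge|w_t|^4$ and $|w_{t+1}|/R_j^3\ge(|w_t|/R_j^3)^N$. Therefore $\log R_{j+1}\ge N^T\log R_j$, and so $\log\log R_{j+1}\ge\ell_j/j\ge\ell_{j+1}/j^2$. Together with \eqref{eq:ell}, this gives \eqref{eq:sizes} for $j+1$. Thus $f$ is a transcendental entire function, and \ref{C4} holds. Property \ref{C3} follows from \eqref{eq:ell}, since $\prod(1-1/4j)=0$.

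\paragraph*{Estimating the errors.} Lemma~\ref{lem:int}, with $Q=E_j$ and with $Q=1$, gives
\begin{align}
f(z)&=g_j(z)+O\bigl(R_j^{-1/2}|a_j|R_j^{N_j}\bigr),&&R_j/2\le|z|\le2R_j,\label{eq:E1}\\
f(z)&=a_{j+1}z^{N}\bigl(1+O(R_j^{-1/2})\bigr),&&R_j^2\le|z|\le R_{j+1}^{1/2}.\label{eq:E2}
\end{align}
Let $|\zeta|\le s$ and $\beta=s\max_{|\xi|\le s}|q_j'(\xi)|$, and assume that $N_j|\lambda_j|s\le1$ and $|\lambda_{j+1}|\beta\le6$. Then
\[
\frac{g_j(\pi_j(\zeta))}{w_0}=1+\kappa_j\int_0^\zeta(1+\lambda_j\xi)^{N_j-1}q_j'(\xi)\,d\xi=1+\kappa_j\bigl(q_j(\zeta)-q_j(0)+O(N_j|\lambda_j|s\beta)\bigr).
\]
Write $f^{t+1}(\pi_j(\zeta))=w_te^{\delta_t}$. The last formula and \eqref{eq:E1} determine $\delta_0$. By \eqref{eq:E2} and induction, the $\delta_t$ stay bounded and $\delta_{t+1}=N\delta_t+O(R_j^{-1/2})$ for $t<T$. Consequently
\begin{equation}\label{eq:H}
H_j=\frac{\exp(\lambda_{j+1}(q_j+e_j))-1}{\lambda_{j+1}},\qquad e_j=O\bigl(N_j|\lambda_j|s\beta+|\kappa_j|\beta^2+R_j^{-1/3}\bigr)\quad\text{on }\overline{B(0,s)}.
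\end{equation}
For $s=j$ we have $\beta\le e^{2j}$, and \ref{C1} follows.

Now let $q_j=Q_\Lambda$ and let $s$ be as in \ref{C2}. Then $\beta\le3s^2/\Lambda$ and $|\lambda_{j+1}|s^2/\Lambda\le2$. By \eqref{eq:ell}, $|\lambda_j|s\le\exp(-\ell_j/2j+O(j))$, and $|\kappa_j|\beta\le6N^{-T}$. So \eqref{eq:H} applies and $|e_j|\le s^2/4\Lambda$. By Rouch\'e's theorem, $q_j+e_j$ maps $B(0,s)$ over $B(0,s^2/2\Lambda)$. Since $\exp B(0,\rho)\supset B(1,\rho/2)$ for $\rho\le1$, we obtain the inclusion in \ref{C2}.

In this case $g_j(z)=a_jz^{N_j}(1-z/z^*)$ with $z^*=p_j(1+O(1/j))$. By \eqref{eq:E1} and Rouch\'e's theorem, $f$ has a zero in $B(z^*,R_j/4)\subset\pi_j(B(0,S_j))$. This completes \ref{C2}.

\paragraph*{Estimating the growth.} For $R_j\le r\le R_{j+1}$ we have $M_f(r)\le r^J\prod_c(1+r/|c|)=O(r^{N_{j+2}})$. Here $N_{j+2}=(1+o(1))j$, while $\log\log\log r\ge j\log2-3\log j$ by \eqref{eq:sizes}. This is (c).

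\subsection{Prescribed order}
Let $\alpha_j$ equal $j^{-1/2}$, $\alpha$ or $j$ according as $\alpha=0$, $0<\alpha<\infty$ or $\alpha=\infty$. Put $R_j=e^{j^2}$ and $\nu_j=\lceil R_j^{\alpha_j}\rceil$, so that $\nu_j\ge j^3\nu_{j-1}$ for $j\ge J$. Take $\pi_j(\zeta)=R_j+\zeta$, $n_j=j-J$ and $S_j=2R_j$. The polynomial
\[
\chi_\nu(t)=\sum_{i=\nu}^{2\nu-1}\binom{2\nu-1}{i}t^i(1-t)^{2\nu-1-i}
\]
satisfies $1-\chi_\nu(t)=\chi_\nu(1-t)$ and $|\chi_\nu(t)|\le(4|t|(1+|t|))^\nu$. Define
\[
h_j(z)=R_{j+1}+q_j(z-R_j),\qquad P_J=0,\qquad P_{j+1}(z)=P_j(z)+\bigl(h_j(z)-P_j(z)\bigr)\chi_{\nu_j}(z/R_j).
\]
For $r\ge R_j$ we have $M_{h_j}(r)\le r^j$, and induction gives $M_{P_{j+1}}(r)\le r^{3\nu_j}$. Hence $|h_j-P_j|\le e^{\nu_j/10}$ on $B(0,2R_j)$. It follows that $|P_{j+1}-P_j|\le e^{-\nu_j/2}$ on $B(0,R_j/10)$, and $|P_{j+1}-h_j|\le e^{-\nu_j/2}$ on $B(R_j,R_j/10)$. So $f=\lim P_j$ is entire, $f(0)=0$, and
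\begin{equation}\label{eq:ord}
|H_j-q_j|\le2e^{-\nu_j/2}\quad\text{on }B(0,R_j/10).
\end{equation}
Properties \ref{C1}, \ref{C3} and \ref{C4} are immediate. In \ref{C2} we have $0\in\pi_j(B(0,S_j))$ and $s<R_j/10$, so the inclusion follows from \eqref{eq:ord} and Rouch\'e's theorem.

For $R_j/10\le r\le R_{j+1}/10$ we have $\log M_f(r)\le3\nu_j\log(10r)+1$, so the order is at most $\alpha$. If $q_j=Q_\Lambda$, then $|f(0)-h_j(0)|\ge1$. Apply Hadamard's theorem to $f-h_j$ on the circles of radii $R_j/10$, $R_j$ and $10R_j$ about $R_j$. By \eqref{eq:ord}, this gives $\log M_f(11R_j)\ge\nu_j/3$. As this happens for infinitely many $j$, the function $f$ is transcendental and of order $\alpha$. \qed

\section{The lower bound: the proof of Theorem~\ref{thm:B}}
Let $U$ be the given component and let $z_0\in U$ have unbounded orbit $(z_n)$. After conjugating by a translation, we may assume that $0\in J(f)$ and that $f$ has infinitely many zeros. Suppose that $\log M_f(R)\le A\log R\,\log\log\log R$ for arbitrarily large $R$, where $0<A<1/\log2$. Below, $R$ is such a radius and all constants are independent of $R$.

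Fix $\theta\in(0,1)$ and $A'$ with $A/(1-\theta)<A'<1/\log2$. Put $\lambda=\log\log R$ and $N=A'\log\lambda$, so that $2^N=\lambda^\gamma$ with $\gamma<1$. By Jensen's formula, each of $f$ and $f'$ has at most $N$ zeros in $\overline{B(0,R^\theta)}$.

\paragraph*{A long expanding annulus.} Write $f(z)=cz^p\prod(1-z/a)\,g(z)$ with $g(0)=1$, the product being over the non-zero zeros with $|a|\le R^\theta$. The maximum principle gives $\log|g|\le(\log R)^2$ on $B(0,R)$. By the Borel--Carath\'eodory inequality, $\log g$ and $zg'/g$ are $o(1)$ on $B(0,R^{\theta/2})$.

The interval $[\lambda/2,3\lambda/4]$ contains an interval $I$ of length $\lambda/5N$ whose distance from each number $\log\log|a|$ is at least $1$. Let $\mathcal A=\{z:\log\log|z|\in I\}$, and let $r$ be its inner radius. For $z\in\mathcal A$, each $a$ satisfies $|a|\le|z|^{1/e}$ or $|a|\ge|z|^e$, and at least three are of the first kind. Hence
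\begin{equation}\label{eq:ann}
|zf'(z)/f(z)|\ge2,\qquad|z|^2\le|f(z)|\le M_f(|z|)\le|z|^{2N}\qquad(z\in\mathcal A).
\end{equation}

\paragraph*{Bounding the contraction.} Let $n-1$ be the first index with $|z_{n-1}|\ge r$, and put $\rho=|z_n|$. By \eqref{eq:ann}, $r^2\le\rho\le r^{4N^2}$, and $|z_i|\le\sqrt\rho$ for $i<n$. Let $D_n=B(z_n,\rho/10)$, and let $D_i$ be the component of $f^{-1}(D_{i+1})$ that contains $z_i$. The circle $|z|=\rho/2$ is mapped outside $B(0,2\rho)$, so $D_i\subset B(0,\rho/2)$ for $i<n$.

Points of $D_i$ therefore leave $B(0,\rho/2)$ for the first time after exactly $n-i$ steps, and the $D_i$ are pairwise disjoint. They are simply connected, and each map $f\colon D_i\to D_{i+1}$ is proper, of degree $1+m_i$ where $m_i$ counts the critical points in $D_i$. Hence $f^n\colon D_0\to D_n$ has degree at most $2^{\sum m_i}\le2^N$.

Let $\varphi\colon\D\to D_0$ be conformal with $\varphi(0)=z_0$. For large $R$, the domain $D_0$ omits a given periodic point of $f$. By Koebe's theorems there are constants $C$ and $\delta\in(0,1)$ such that $|\varphi'(\zeta)|\le C$ and $|\varphi(\zeta)-z_0|\le\dist(z_0,\partial U)/2$ for $|\zeta|\le\delta$.

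The function $b=10(f^n\circ\varphi-z_n)/\rho$ is a Blaschke product of degree at most $2^N$ with $b(0)=0$. Jensen's formula gives $\max_{|\zeta|=\delta}|b|\ge\delta^{2^N}$. So $|b'(\zeta)|\ge\delta^{2^N}$ for some $|\zeta|\le\delta$. The point $z=\varphi(\zeta)$ then satisfies
\[
f^n(z)\in D_n,\qquad|(f^n)'(z)/f^n(z)|\ge\delta^{2^N}/11C.
\]

\paragraph*{Iterations.} By \eqref{eq:ann}, the orbit of $f^n(z)$ stays in $\mathcal A$ for at least $T=\lambda/(5N\log2N)-4$ steps, and each step at least doubles the logarithmic derivative. By Lemma~\ref{lem:koebe}, that derivative never exceeds $8/\dist(z_0,\partial U)$. Hence $T=O(2^N)=O(\lambda^\gamma)$. This is false for large $R$, because $N=O(\log\lambda)$. \qed

\section{Unbounded wandering domains: the proof of Theorem~\ref{thm:C}}
The function will have critical points $c_l$ of high multiplicity near the negative axis, grouped in pairs $(c_{2k},c_{2k+1})$. An iterate of $f$ will map each pair to the next, passing near the positive axis on the way. After finitely many pairs, both points land in one region on which $f$ is nearly constant, and this will place them in the same Fatou component. We then start again with a pair that is much further apart.

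\subsection{Setting the stage}
Fix $\alpha\in[0,\frac12]$, a small numerical constant $\eps>0$, and then a large integer $k_0$. Write $\langle t\rangle$ for the least even integer not less than $t$. We shall choose increasing numbers $x_l$ and even integers $K_l$ for $l\ge2k_0$. Put $N_*=N_{2k_0}=\langle k_0^{10}\rangle$, $N_{l+1}=N_l+K_l$ and $x_{2k_0-1}=k_0^{10}$. The real model is $P=\lim P_l$, where
\[
P_l(z)=\int_0^zN_*t^{N_*-1}\prod_{2k_0\le p<l}(1+te^{-x_p})^{K_p}\,dt .
\]
Let $e^{-N_la_l}$ be the leading coefficient of $P_l$, and put
\[
m_l(x)=\log P_l(e^x),\qquad m(x)=\log P(e^x),\qquad y_l=N_l(x_l-a_l)-\log\binom{N_{l+1}}{N_l}.
\]
The number $y_l$ will approximate $\log|f(c_l)|$. We shall always have $N_l\le e^{x_{l-1}}$. Directly from the definitions, for $x\ge1$,
\begin{gather}
N_l(x-a_l)\le m_l(x)\le N_lx,\qquad0\le m_{l+1}(x)-m_l(x)\le K_le^{x-x_l},\label{eq:m}\\
0\le a_l\le x_{l-1},\qquad a_{l+1}\le a_l+K_lx_l/N_l+1,\label{eq:a}\\
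y_l=N_l\bigl(x_l-a_l-\log(N_{l+1}/N_l)+O(1)\bigr).\label{eq:y}
\end{gather}

\paragraph*{The cycles.} Cycle $k$ consists of the indices $2k$ and $2k+1$ and an integer $j=j_k\ge0$. Write $X=x_{2k}$, $Y=x_{2k+1}$ and $d=N_{2k+1}$; primes will refer to cycle $k+1$. Put
\[
u_0=X,\qquad u_1=y_{2k},\qquad u_{n+1}=m_{2k+1}(u_n)\quad(1\le n<j),\qquad L=Y/u_j.
\]
Each cycle is of one of two types.
\begin{itemize}[nosep]
\item In an \emph{opening} cycle, $K_{2k}=\langle\exp(X\max\{\alpha,8/k\})\rangle$, $j=\lceil X\rceil$ and $Y=2u_j$.
\item In an \emph{ordinary} cycle, $K_{2k}=\langle N_{2k}/k^2\rangle$.
\end{itemize}
Cycle $k_0$ is opening, with $X=k_0^{12}$. We shall maintain
\begin{gather}
k^{10}\le N_{2k}\le e^{x_{2k-1}},\qquad\max\{k^{10},k^2x_{2k-1}\}\le X\le d^{1/10},\qquad j\le2X,\label{eq:I1}\\
1+1/k\le L\le d/k^3,\qquad\text{and}\qquad L\ge1+3/k\ \text{ if }j=0.\label{eq:I2}
\end{gather}
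By \eqref{eq:m}--\eqref{eq:I1}, $u_1\ge N_{2k}X/3\ge k^2X$ and $u_{n+1}\ge du_n/2$ for $1\le n<j$. Moreover
\begin{equation}\label{eq:small}
a_{2k+1}+\log d=O(u_j/k^2).
\end{equation}
Indeed, the left side is $O(X/k^2)$ in an ordinary cycle, and it is $O(X)$ in an opening cycle, where $j\ge1$. In an ordinary cycle we also have $u_1=dX(1+O(k^{-2}))$.

We now choose $K_{2k+1}$. After doing so we put $v_1=y_{2k+1}$, and $u_{j+1}=m_{2k+2}(u_j)$ if $j\ge1$.

\emph{Braking: $L\ge1+3/k$.} Take $K_{2k+1}=\langle e^{Y/k}\rangle$. Since $Y-u_j\ge2Y/k$, estimates \eqref{eq:m}, \eqref{eq:y} and \eqref{eq:small} give
\begin{equation}\label{eq:brake}
u_{j+1}=du_j\bigl(1+O(k^{-2})\bigr),\qquad v_1=dY\bigl(1-1/k+O(k^{-2})\bigr).
\end{equation}

\emph{Overtaking: $L<1+3/k$.} Here $j\ge1$ and $Y/2k\le Y-u_j\le3Y/k$. Take $K_{2k+1}=\langle k^4dYe^{Y-u_j}\rangle$. For $2\le r\le e^Y$ we have
\[P_{2k+2}(r)\ge\tfrac r2P_{2k+2}'(r/2)\ge\exp(K_{2k+1}re^{-Y}/4).\]
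Together with \eqref{eq:m} and \eqref{eq:y}, this gives
\begin{equation}\label{eq:over}
k^4dY/4\le u_{j+1}\le2k^4dY,\qquad v_1=dY(1+O(1/k)).
\end{equation}

In both cases,
\begin{equation}\label{eq:K}
d^2\le e^{Y/2k}\le K_{2k+1}\le e^{4Y/k},\qquad k^3Y/2\le u_{j+1},\,v_1\le2k^4dY.
\end{equation}

If $j=0$ and $v_1<(1+\frac3{k+1})u_1$, we call cycle $k$ \emph{closing}. We then let cycle $k+1$ be opening, with $X'=v_1$. Otherwise cycle $k+1$ is ordinary, with
\[
X'=u_{j+1},\qquad v_{n+1}=m_{2k+3}(v_n),\qquad Y'=v_{j+1},
\]
and with $j'=j$ after braking and $j'=j-1$ after overtaking. Either way, \eqref{eq:I1} for $k+1$ follows from \eqref{eq:K}.

Condition \eqref{eq:I2} is clear for an opening cycle, so let cycle $k+1$ be ordinary. We have $u_1'=d'X'(1+O(k^{-2}))$. Since $m_{2k+2}(v_1)\le v_2\le d'v_1$, also $v_2=d'v_1(1+O(k^{-2}))$. By \eqref{eq:m}, a later step from a point $x$ multiplies it by $d'(1+O(X'/x))$, and these errors add up to $O(k^4/d')=O(k^{-2})$. Hence
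\[
u_n'=(d')^nu_{j+1}(1+O(k^{-2})),\qquad v_{n+1}=(d')^nv_1(1+O(k^{-2})).
\]
After braking, \eqref{eq:brake} yields
\begin{equation}\label{eq:L}
L'=L\bigl(1-1/k+O(k^{-2})\bigr).
\end{equation}
After overtaking, \eqref{eq:over} yields $L'\asymp d'/k^4$. This proves \eqref{eq:I2} for $k+1$; when $j=0$, its last clause holds because cycle $k$ is not closing. The recursion is complete.

The function $m$ is a convex bijection of $\R$, with $m'\ge N_*$ and $0\le m(0)\le1$. Put
\[
s_l=N_le^{x_{l-1}}/\eps,\qquad\nu_0(x)=N_*+\sum_l\frac{K_l}{1+e^{x_l-x}}.
\]
For $l\in\{2k,2k+1\}$, let $l^+=l+2$ if cycle $k$ is not closing. If it is closing, let $(2k+1)^+=2k+2$ and leave $(2k)^+$ undefined.

\begin{lem}\label{lem:par}
\begin{enumerate}[label=(\alph*)]
\item Infinitely many cycles are closing, and $\limsup_l\log N_{l+1}/x_l=\alpha$.
\item $N_{l+1}s_l\le\eps e^{x_l}$ for all $l$.
\item If $l$ belongs to cycle $k$ and $l^+$ is defined, then
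\[
m^{-j_k}(x_{l^+})=y_l+O(\eps),\qquad\prod_{n=1}^{j_k}\nu_0\bigl(m^{-n}(x_{l^+})\bigr)^2\le\exp\bigl(N_{l+1}^{1/4}\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(a) Suppose that from some point on no cycle is closing. Each overtaking lowers $j$, so eventually all cycles are braking. Then \eqref{eq:L} forces $L\to0$, contradicting \eqref{eq:I2}. The quotient $\log N_{l+1}/x_l$ tends to $\alpha$ along the first indices of opening cycles, and is $O(1/k)$ at all other indices.

(b) We need $x_l-x_{l-1}\ge\log N_l+\log N_{l+1}+2\log(1/\eps)$. For $l=2k$ this follows from \eqref{eq:I1} and $\log d\le X/2+1$. For $l=2k+1$ it follows from \eqref{eq:small} and \eqref{eq:K}: in a braking cycle $Y-X\ge2Y/k$ and $\log N_{2k+2}\le Y/k+1$, while in an overtaking cycle $X\le Y/k^2$.

(c) This is trivial for $j=0$, so let $j\ge1$. We have $u_n\le Y/2$ for $n<j$, $u_j\le Y$, and $v_n\le Y'/2$ for $n\le j$. By \eqref{eq:m}, $m(u_n)=u_{n+1}+O(1)$ and $m(v_n)=v_{n+1}+O(1)$ for $1\le n\le j$. Since $m'\ge N_*$, the backward $m$-orbits of $u_{j+1}$ and $v_{j+1}$ stay within $O(1/N_*)$ of the $u_n$ and $v_n$. This gives the first claim.

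Next, $Y=Lu_j\le d^{j+2}$, so $\nu_0(u_n)\le3k^4dY\le d^{j+4}$. Also $\nu_0(v_n)\le3N_{2k+2}$. The second claim follows because $j\le2d^{1/10}$ and $|(\log\nu_0)'|\le1$.
\end{proof}

\subsection{The entire function}
For complex numbers $|\omega_l|\le\eps$ put $w_l=x_l+\omega_l+\pi\ii$, $c_l=e^{w_l}$, and
\[
f(z)=\int_0^zN_*t^{N_*-1}\prod_l(1-t/c_l)^{K_l}\,dt.
\]
The order of a canonical product equals the exponent of convergence of its zeros. So, by Lemma~\ref{lem:par}(a), $f'$ and $f$ have order $\alpha$. Put
\[
A_l=\exp\Bigl(-N_la_l-\sum_{p<l}K_p\omega_p\Bigr),\qquad\Theta_l=N_l\omega_l-\sum_{p<l}K_p\omega_p .
\]

\paragraph*{Near the negative axis.} By Lemma~\ref{lem:par}(b) and Lemma~\ref{lem:int},
\begin{align}
f(z)&=A_lz^{N_l}(1+O(\eps)),&&|z|=s_l,\label{eq:V1}\\
f'(z)&=N_lA_lz^{N_l-1}(1-z/c_l)^{K_l}(1+O(\eps)),&&s_l\le|z|\le s_{l+1}.\label{eq:V2}
\end{align}
We integrate along the ray through $c_l$. As $N_l$ and $K_l$ are even, the main terms all have argument $\im\Theta_l$. So on this ray, for $s_l\le|z|\le s_{l+1}$,
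\begin{equation}\label{eq:V3}
f(z)=(1+O(\eps))\,e^{\ii\im\Theta_l}|A_l|\int_0^{|z|}N_lt^{N_l-1}(1-t/|c_l|)^{K_l}\,dt.
\end{equation}
In particular, by the beta integral,
\begin{equation}\label{eq:cv}
f(c_l)=\exp(y_l+\Theta_l+e_l),\qquad e_l=O(\eps).
\end{equation}

\paragraph*{Near the positive axis.}
\begin{lem}\label{lem:G}
There is a univalent map $G$ on $\{|\im W|<10\}$, depending continuously on $(\omega_l)$ in the product topology, such that
\[
f(e^{G(W)})=e^W,\qquad G(W)=m^{-1}(\re W)+O(\eps),\qquad|G'(W)|\ge\nu_0(m^{-1}(\re W))^{-2}.
\]
\end{lem}
\begin{proof}
For $|\im w|\le\frac1{10}$ put $\tau_l=-e^w/c_l$ and
\[
S(w)=\log(e^wf'(e^w))=\log N_*+N_*w+\sum K_l\log(1+\tau_l),\qquad\nu=S'=N_*+\sum\frac{K_l\tau_l}{1+\tau_l}.
\]
Since $|\arg\tau_l|\le\frac15$, we have $|\arg\nu|\le\frac15$, $|\nu(w)|\asymp\nu_0(\re w)$ and $\nu'=O(|\nu|)$. For $t\ge0$ we have $\nu_0(x-t)\ge\max\{N_*,e^{-t}\nu_0(x)\}$, and therefore $\int_0^\infty|e^{S(w-t)}|\,dt=O(|e^{S(w)}/\nu(w)|)$. Integrating by parts,
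\[
f(e^w)=\int_0^\infty e^{S(w-t)}dt=\frac{e^{S(w)}}{\nu(w)}+\int_0^\infty\frac{e^S\nu'}{\nu^2}(w-t)\,dt=\frac{e^{S(w)}}{\nu(w)}\bigl(1+O(1/N_*)\bigr).
\]
So there is a branch $\Phi=S-\log\nu+O(1/N_*)$ of $\log f(e^w)$, and $\Phi'=\nu(1+O(1/N_*))$. As $\re\Phi'>0$, it is injective on the strip.

The same formulas with all $\omega_l=0$ describe $m$. Comparing term by term gives $\Phi(x)-m(x)=O(\eps\nu_0(x))$ for real $x$. Also $\Phi'(w)=\nu_0(x)(1+O(r+\eps))$ for $|w-x|\le r\le\frac1{10}$. With $x=m^{-1}(\re W)$ we thus have $\Phi(w)-W=\nu_0(x)(w-x+O(\eps+r^2))$ on $|w-x|=r$. By Rouch\'e's theorem, $\Phi(w)=W$ has a solution with $w-x=O(\eps)$. Take $G=\Phi^{-1}$.
\end{proof}
Since $m^{-1}$ is a strong contraction, $G^n(W)=m^{-n}(\re W)+O(\eps)$ uniformly in $n\ge1$.

\paragraph*{Choosing the parameters.} For $l$ in cycle $k$, let $\vartheta_l=\pi$ if $j_k=0$, and $\vartheta_l=0$ otherwise. We regard the $\Theta_l$ as independent variables in the compact convex set $\mathcal Z=\prod_l\overline{B(\ii\vartheta_l,\frac1{10})}$. They determine the $\omega_l$ through
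\[
\omega_{2k_0}=\Theta_{2k_0}/N_*,\qquad\omega_l=\omega_{l-1}+(\Theta_l-\Theta_{l-1})/N_l.
\]
As $N_{l+2}\ge2N_l$, we get $|\omega_l|=O(1/N_*)\le\eps$, as required.

Define $\mathcal T(\Theta)_l=G^{j_k}(w_{l^+})-y_l-e_l$ if $l^+$ is defined, and $\mathcal T(\Theta)_l=\pi\ii$ otherwise. By \eqref{eq:cv} and Lemmas~\ref{lem:par}(c) and~\ref{lem:G}, $\mathcal T(\Theta)_l=\ii\vartheta_l+O(\eps)$. So $\mathcal T$ is a continuous self-map of $\mathcal Z$, and the Schauder--Tychonoff theorem provides a fixed point. From now on $f$ is the corresponding function. Whenever $l^+$ is defined, it satisfies
\begin{equation}\label{eq:rel}
f(c_l)=\exp G^{j_k}(w_{l^+}),\qquad\text{and hence}\qquad f^{j_k+1}(c_l)=c_{l^+}.
\end{equation}

Let $V_k$ be the arc that runs radially from $c_{2k}$ to the circle $|z|=s_{2k+1}$, then the short way along that circle, and then radially to $c_{2k+1}$. On the circular part, the argument of $A_{2k+1}z^{N_{2k+1}}$ moves linearly from $\im\Theta_{2k}$ to $\im\Theta_{2k+1}$. So \eqref{eq:V1} and \eqref{eq:V3} show that, on $V_k$,
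\begin{equation}\label{eq:arc}
|\arg f-\vartheta_{2k}|\le\tfrac15,\qquad(1-O(\eps))|f(c_{2k})|\le|f|\le(1+O(\eps))|f(c_{2k+1})|.
\end{equation}

\subsection{The critical points lie in the Fatou set}
For $l$ in cycle $k$ let $D_l=B(c_l,\delta_k|c_l|)$, where $\delta_k=1/(100k^2)$. If $l=2k$ and cycle $k$ is opening, use instead the larger set
\[
D_l=\{z:|\arg(z/c_l)|<\tfrac12,\ K_l^{-1/2}<|z/c_l|<1.1\}.
\]
We claim that
\begin{equation}\label{eq:trap}
|f(z)/f(c_l)-1|\le\exp\bigl(-N_{l+1}^{1/3}\bigr)\qquad(z\in D_l).
\end{equation}
To see this, integrate \eqref{eq:V2} along the segment from $c_l$ to $z$, and use $|f(c_l)|\ge\frac12|A_lc_l^{N_l}|/\binom{N_{l+1}}{N_l}$.

When $D_l$ is a disk, $N_l\le k^2K_l$, and the left side of \eqref{eq:trap} is at most
\[4N_l(1+\delta_k)^{N_l}\bigl(e(1+k^2)\delta_k\bigr)^{K_l}\le2^{-K_l}.\]
This suffices, since $K_l\ge N_{l+1}/2k^2$ and $N_{l+1}\ge k^{10}$.

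In the other case $|1-z/c_l|\le\exp(-0.3K_l^{-1/2})$, and the left side is at most $8N_l(1.1N_{l+1})^{N_l}e^{-0.3\sqrt{K_l}}$. This suffices because $N_l\le e^{X/k^2}$, $N_{l+1}\le2K_l\le e^X$ and $\sqrt{K_l}\ge e^{4X/k}$.

Suppose that $l^+$ is defined. By Lemmas~\ref{lem:par}(c) and~\ref{lem:G} and Koebe's $\frac14$-theorem, $G^{j_k}(B(w_{l^+},\delta_{k+1}/2))$ contains the disk about $G^{j_k}(w_{l^+})$ of radius $\frac18\delta_{k+1}\exp(-N_{l+1}^{1/4})$. Hence \eqref{eq:rel} and \eqref{eq:trap} give
\[
f^{j_k+1}(D_l)\subset D_{l^+}.
\]
If cycle $k$ is closing, then $f(c_{2k+1})=c_{2k+2}$ and $y_{2k}>(1-\frac3{k+1})x_{2k+2}$, whereas $K_{2k+2}^{-1/2}\le\exp(-\frac4{k+1}x_{2k+2})$. So \eqref{eq:arc} and \eqref{eq:trap} give
\begin{equation}\label{eq:close}
f(V_k\cup D_{2k})\subset D_{2k+2}.
\end{equation}
Thus an orbit starting in some $D_l$ passes forever through these sets and their pull-backs under $G$. Each step at least squares its modulus. Therefore every $D_l$ lies in $F(f)$, and so does $V_k$ when cycle $k$ is closing.

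\subsection{Joining the critical points}
Let $\mathcal A_k=\{r_k<|z|<s_{2k+2}\}$, where $r_k=s_{2k}$ for an opening cycle and $r_k=e^{x_{2k}-10}$ for an ordinary one. The only critical points in $\mathcal A_k$ are $c_{2k}$ and $c_{2k+1}$. Put
\[\mathcal A_k'=\{y_{2k}-20<\log|z|<4y_{2k+1}\}.\]
We claim that
\begin{equation}\label{eq:bdry}
f(\partial\mathcal A_k)\cap\mathcal A_k'=\emptyset.
\end{equation}
On the inner circle, \eqref{eq:V1}, \eqref{eq:V2} and Lemma~\ref{lem:par}(b) bound $|f/f(c_{2k})|$ by $4(2\eps)^{N_{2k}}$ in an opening cycle, and by $4(8e^{-9})^{N_{2k}}$ in an ordinary one. On the outer circle, \eqref{eq:V1} and \eqref{eq:K} give $\log|f|\ge N_{2k+2}>4dY\ge4y_{2k+1}$.

For $n\ge0$ let $\sigma_n=\exp G^n(\R)$. This is an arc from $0$ to $\infty$ in the sector $|\arg z|\le\frac1{10}$, and $f(\sigma_{n+1})=\sigma_n$.

\begin{lem}\label{lem:join}
For every $k$ there is a simply connected domain $\Omega_k\subset F(f)\cap\mathcal A_k$ that contains $c_{2k}$ and $c_{2k+1}$ and is disjoint from some $\sigma_n$.
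\end{lem}
\begin{proof}
For a closing cycle, take a thin neighbourhood of $V_k$. By Lemma~\ref{lem:par}(a) we may argue by backward induction. So let cycle $k$ be non-closing, put $j=j_k$, and suppose that $\Omega_{k+1}$ has been found and avoids $\sigma_n$.

Off $\sigma_n$ there is a branch of the logarithm with imaginary part in $[-\frac1{10},2\pi+\frac1{10}]$, and it sends each $c_l$ to $w_l$. With this branch, let $\Omega'=\exp G^j(\log\Omega_{k+1})$. This is a simply connected domain in $F(f)$. By \eqref{eq:rel}, it contains $f(c_{2k})$ and $f(c_{2k+1})$.

On $\Omega_{k+1}$ we have $X'-10<\log|z|<2Y'$. Convexity gives $m(2x+1)\ge2m(x)+1$, and hence $m^{-j}(2Y')\le2m^{-j}(Y')+1$. By Lemmas~\ref{lem:par}(c) and~\ref{lem:G}, it follows that $\Omega'\subset\mathcal A_k'$.

If $j\ge1$, let $D=\mathcal A_k'\cap\{|\arg z|<\frac12\}$. If $j=0$, let $D$ be the component of $\mathcal A_k'\setminus\sigma_n$ that contains $\Omega'=\Omega_{k+1}$. In both cases $D$ is simply connected and contains $\Omega'$. By \eqref{eq:arc}, it also contains $f(V_k)$.

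Let $W$ be the component of $f^{-1}(D)$ containing $V_k$. By \eqref{eq:bdry}, $W\subset\mathcal A_k$. So $f\colon W\to D$ is a proper map between simply connected domains, with critical points $c_{2k}$ and $c_{2k+1}$. Its degree is therefore $1+K_{2k}+K_{2k+1}$.

The set $\Omega_k=W\cap f^{-1}(\Omega')$ contains both critical points, and its components are simply connected. By the Riemann--Hurwitz formula, their number is the degree minus $K_{2k}+K_{2k+1}$, which is one. Finally, $\Omega_k$ avoids $\sigma_{n+j+1}$, because $f^{j+1}(\Omega_k)\subset\Omega_{k+1}$.
\end{proof}

\subsection{Conclusion of the proof}
Let $U$ be the Fatou component containing $c_{2k_0}$. Consider an opening cycle $k$, and put $n=\sum_{k_0\le i<k}(j_i+1)$. Since $x_{2i+2}\ge2^{j_i+1}x_{2i}$, we have $n\le\log_2X$. By \eqref{eq:rel}, \eqref{eq:close} and Lemma~\ref{lem:join}, the Fatou component containing $f^n(U)$ contains both $c_{2k}$ and $c_{2k+1}$.

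Suppose that $U$ is bounded. Then $f^n(U)$ is that whole component, so $c_{2k+1}\in f^n(U)$. Choose $k$ so large that $U\subset B(0,e^X)$. For $X\le x\le Y/2$, \eqref{eq:m} gives
\[\log M_f(e^x)\le m(x+\eps)\le2dx.\]
On the other hand $j\ge X\ge3n+1$, so $Y/2=u_j\ge(d/2)^{j-1}X\ge(2d)^nX$. Hence $\log|f^n|\le Y/2$ on $U$. This contradicts $\log|c_{2k+1}|\ge Y-\eps$, and so $U$ is unbounded.

By Baker's theorem, all Fatou components of $f$ are now simply connected. Let $(z_n)$ be the orbit of $c_{2k_0}$, and suppose that $z_i$ and $z_{i+p}$ lie in the same component for some $p\ge1$. Integrating the estimate of Lemma~\ref{lem:koebe} along a path between them shows that $|z_{n+p}/z_n|$ is bounded. This is impossible, as $|z_{n+1}|\ge|z_n|^2$. Thus $U$ is an unbounded wandering domain of a function of order $\alpha$. \qed

\end{document}
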